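\documentclass[10pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\begin{document}
\title{Birational classification of Poisson structures of rank two:\\ the uniruled case and threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify smooth complex projective Poisson threefolds up to birational equivalence and finite covers. The case that remained open is the one where the symplectic foliation is uniruled. We give normal forms in this case for Poisson structures of rank two on normal projective varieties of any dimension.
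\end{abstract}

\section*{Introduction}

Projective Poisson surfaces were classified birationally by Ingalls \cite{In} and by Bartocci and Macr\`\i\ \cite{BM}. Besides K3 and abelian surfaces, one finds the cotangent bundles of curves, the products of an elliptic curve with $\C^*$, and the plane with a bivector vanishing on a cubic. This list is the classical counterpart of Artin's conjectural list of noncommutative surfaces \cite{Ar}.

In dimension three the corresponding problem has been solved only under additional hypotheses (see the survey \cite{Py}). Druel \cite{Dr} treated bivectors with finitely many zeros. The case of $\PP^3$ is due to Cerveau and Lins Neto \cite{CL} (see also \cite{Po}), and that of Fano threefolds of Picard number one to Loray, Pereira and Touzet \cite{LPT1}. The most general result is the structure theorem of \cite{LPT2}, extended to singular spaces in \cite{DO}. It describes the Poisson threefolds whose symplectic foliation is not uniruled. It leaves out every bivector which vanishes along a divisor, and also many which do not. For these, the foliated minimal model program \cite{CS} provides Mori fibrations tangent to the foliation, but not normal forms for the bivector. A reduction of singularities adapted to Poisson threefolds was recently obtained in \cite{LMPZ}. In higher dimension, structures of rank two have been described when they are regular \cite{DPPT} and on projective spaces \cite{CM}.

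Here is a typical uniruled example. Two general quadrics $Q_1,Q_2$ define Sklyanin's Poisson structure
$$Q_1\,dQ_2-Q_2\,dQ_1\in H^0(\PP^3,\Omega^1(4))\simeq H^0(\PP^3,\wedge^2T).$$
It is tangent to the quadrics of the pencil $t=Q_1/Q_2$ and vanishes on the elliptic curve $E=\{Q_1=Q_2=0\}$. Projection from a point of $E$ identifies the general quadric birationally with a Poisson plane, whose cubic does not depend on $t$. We shall see that this independence is a general fact. For instance, the bracket $\{x,y\}=txy$, with $t$ central, is not regular on any projective model of $\C(x,y,t)$.

Other examples come from a rational vector field $V$ on a variety $W$. On $W\times\PP^1$ we have the bivectors
$$\partial_x\wedge V\qquad\text{and}\qquad x\partial_x\wedge V,$$
which we call additive and multiplicative. If an involution $\iota$ of $W$ reverses $V$ and fixes a function $f$, the second bivector descends to the quotient by $(w,x)\mapsto(\iota w,f/x)$. We call this quotient twisted.

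We prove that these constructions account for all normal projective Poisson varieties of rank two with uniruled foliation. If the general leaf is not a rational surface, the variety is birational to an additive, multiplicative or twisted one. In the last two cases $V$ is regular on some projective model of $W$. This is the only restriction, and we give complete birational invariants (Theorem \ref{A}). If the general leaf is a rational surface, then after a finite extension of the field of Casimirs the variety is birational to $\PP^2\times T$, with a Poisson structure on $\PP^2$ which does not depend on the point of $T$ (Theorem \ref{B}).

Together with \cite{LPT2}, this gives the classification of threefolds (Theorem \ref{Cthm}). A smooth projective threefold with a nonzero Poisson structure is birational to the cotangent bundle of a foliation on a surface, or is dominated by the product of a Poisson surface and a curve, or is dominated by a three-dimensional commutative algebraic group with an invariant bivector. We do not treat non-uniruled foliations in dimension four or more.

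The proofs use valuations, the uniruledness criterion of Campana and P\u aun, and Weil's regularization theorem. The first section introduces Poisson fields and the three standard constructions. The second collects the birational tools, including a criterion for a rational vector field to be regular on some projective model. The third contains the classification.

\section{Poisson fields of rank two}

\subsection{Poisson varieties and their function fields}

Unless stated otherwise, varieties are irreducible and defined over $\C$. A Poisson variety is a normal variety $X$ with a Poisson bracket on $\OO_X$. Equivalently, it carries a rational bivector $\pi$ with $[\pi,\pi]=0$ and with no pole along any prime divisor. We write $\{g,h\}=\pi(dg,dh)$. Rational maps between Poisson varieties are required to preserve the brackets.

\begin{definition}
A Poisson field is projective if it is the function field of a normal projective Poisson variety. A derivation of a function field $L$ is regularizable if it is a regular vector field on some smooth projective model of $L$.
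\end{definition}

Throughout the paper $K$ is a finitely generated Poisson field of rank two, that is, $\pi\neq0$ and $\pi\wedge\pi=0$. Its field of Casimirs $k=\{c\in K:\{c,K\}=0\}$ is algebraically closed in $K$. Derivations and brackets extend uniquely to finite extensions, and we keep the same notation for them. In particular, if $k_1/k$ is finite, then $K\otimes_kk_1$ is a Poisson field whose field of Casimirs is $k_1$.

We say that $K$ has \emph{rational leaves} if $K\otimes_k\bar k$ is a purely transcendental extension of $\bar k$ of transcendence degree two.

\subsection{The symplectic foliation}

The Hamiltonian vector fields generate a foliation $\F$ of rank two on every model of $K$. A foliation is \emph{uniruled} if a general point lies on a rational curve tangent to it. This is a birational property. We shall use the following two results.

\begin{theo}[\cite{CP}; see {\cite[\S2.2]{LPT2}}]\label{CP}
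If a foliation on a projective manifold is not uniruled, then its canonical class is pseudo-effective.
\end{theo}

On a projective Poisson manifold of rank two, $-K_\F$ is the divisorial part of the zero scheme of $\pi$. So $\F$ is uniruled as soon as $\pi$ vanishes along a divisor.

\begin{theo}[{\cite[Theorem 2]{LPT2}}]\label{LPT}
Let $\F$ be a non-uniruled foliation of codimension one with $K_\F\equiv0$ on a projective manifold. Then a finite \'etale cover of the manifold is a product $Y\times Z$, where $K_Y$ is trivial and $\F$ is pulled back from a foliation on $Z$ with trivial tangent sheaf. If the general leaf is not algebraic, then $Z$ is an equivariant compactification of an abelian Lie group, and its foliation is induced by a subgroup of codimension one.
\end{theo}

\begin{definition}
A ruling of $K$ is a subfield $L\supset\C$ such that $K$ is the function field of a smooth conic $P$ over $L$, and $\F$ is the pull-back of a rank one foliation $\G$ on a model of $L$.
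\end{definition}

Given a ruling, choose a derivation $V$ of $L$ which generates $\G$. Then $\pi=\xi\wedge\tilde V$, where $\tilde V$ is any lift of $V$ to $K$ and $\xi\neq0$ is an $L$-linear derivation of $K$. Thus
\begin{equation}\label{bracket}
\{g,h\}=\xi(g)V(h),\qquad g\in K,\ h\in L.
\end{equation}
We regard $\xi$ as a rational vector field on $P$. Its divisor $\dv\xi$ has degree two and does not depend on the choice of $V$. We call the ruling \emph{regular} if $\dv\xi\geq0$.

\begin{prop}\label{dichotomy}
If $\F$ is uniruled, then either $K$ has rational leaves, or $K$ has a ruling for which $\G$ is not uniruled. A ruling with this property is unique.
\end{prop}

\begin{proof}
Let $X$ be a smooth projective model of $K$. By repeated use of the lemma in \cite[\S2.3]{LPT2}, there is a dominant rational map $X\dashrightarrow W$ with irreducible general fibre such that $\F$ is pulled back from a foliation on $W$, and no algebraic curve through a very general point of $W$ is tangent to that foliation. The rational curves tangent to $\F$ through a very general point therefore lie in the fibres.

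If the fibres are curves, they are rational and $\C(W)$ is the required ruling. Otherwise $\C(W)=k$, and the geometric generic fibre is a uniruled surface. It is thus birational to $B\times\PP^1$ for a curve $B$ over $\bar k$. If $B$ is rational, then $K$ has rational leaves. If $B$ has positive genus, the subfield $\bar k(B)$ of $K\otimes_k\bar k$ is defined by the Albanese map, so it is Galois stable. It descends to a ruling $L$, and the general leaf of $\G$ is a curve of positive genus.

Finally, if $\G$ is not uniruled, the fibre of the ruling is the only rational curve tangent to $\F$ through a very general point. This determines $L$.
\end{proof}

\subsection{The standard Poisson fields}

Let $L$ be a function field and $V\neq0$ a derivation of $L$. We denote by $\mathcal A(L,V)$ and $\mathcal M(L,V)$ the field $L(x)$ with $\{L,L\}=0$ and, respectively,
$$\{x,h\}=V(h),\qquad \{x,h\}=xV(h),\qquad h\in L.$$

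Now let $L'/L$ be a quadratic extension with involution $\iota$, let $V\neq0$ be a derivation of $L'$ with $\iota V\iota=-V$, and let $f\in L^*$. Extend $\iota$ to $\mathcal M(L',V)$ by $\iota(x)=f/x$. For $h\in L'$ we have
$$\{\iota x,\iota h\}=-(f/x)V(\iota h)=\iota\{x,h\}.$$
The fixed field is therefore a Poisson field, which we denote by $\mathcal T(L',\iota,V,f)$.

In the three cases $L$ is a regular ruling. The divisor of $\xi$ is respectively a double point, two rational points, and a point of degree two.

\begin{prop}\label{models}
The field $\mathcal A(L,V)$ is projective. The fields $\mathcal M(L,V)$ and $\mathcal T(L',\iota,V,f)$ are projective if $V$ is regularizable.
\end{prop}

\begin{proof}
Let $W$ be a smooth projective model of $L$. Write locally $V=g_iV_i$, where $V_i$ generates the tangent sheaf of $\G$. The functions $x_i=x/g_i$ are fibre coordinates on the cotangent line bundle of $\G$, and the additive bivector is $\partial_{x_i}\wedge V_i$. It is regular on the $\PP^1$-bundle which compactifies this line bundle. In the multiplicative case, choose $W$ on which $V$ is regular and take $W\times\PP^1$.

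In the twisted case, let $W_0$ be a smooth projective model of $L'$ on which $V$ is regular. The graph of $\iota$ in $W_0\times W_0$ is tangent to $(V,-V)$ and stable under exchange of the factors. So both $V$ and $\iota$ are regular on its normalization $W'$. Write $f=s_1/s_0$, where $s_0,s_1$ are sections of a line bundle on $W'/\iota$. Consider the conic bundle $X'\to W'$ with equation
$$z_1z_2=s_0s_1z_0^2,$$
where $z_1/z_0$ and $z_2/z_0$ take values in that line bundle, and put $x=z_1/(s_0z_0)$. The vector field $x\partial_x=z_1\partial_{z_1}-z_2\partial_{z_2}$ is regular on $X'$. Outside a subset of codimension two, $X'$ is smooth over the smooth locus of $W'$, so $V$ has regular local lifts there. Hence the normalization of $X'$ is a Poisson variety. The involution $\iota$ acts on it regularly, exchanging $z_1$ and $z_2$, and the quotient is the required model.
\end{proof}

\section{Birational tools}

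\subsection{Logarithmic derivations}

Let $v$ be a divisorial valuation of $K$, with valuation ring $\OO_v$. A derivation $\theta$ is \emph{logarithmic} at $v$ if $\theta(g)/g\in\OO_v$ for every $g\in K^*$. Equivalently, $\theta$ is regular along the divisor and tangent to it.

\begin{lem}\label{log}
\begin{enumerate}
\item If $\theta(\OO_v)\subset\OO_v$ and $\theta(c)=0$ for some $c\in K^*$ with $v(c)\neq0$, then $\theta$ is logarithmic at $v$.
\item If $\theta$ is logarithmic at $v$, it is logarithmic at every extension of $v$ to a finite extension of $K$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g\in K^*$ the element $e=g^{v(c)}c^{-v(g)}$ is a unit of $\OO_v$. Hence $v(c)\,\theta(g)/g=\theta(e)/e\in\OO_v$, which proves (1).

Near a general point of the divisor, a finite cover is given in analytic coordinates $(t,y_2,\dots,y_n)$ by $t=s^r$. The vector fields $t\partial_t$ and $\partial_{y_i}$ lift to $\frac1r s\partial_s$ and $\partial_{y_i}$. This proves (2).
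\end{proof}

\begin{lem}\label{basechange}
If $K$ is projective and $k_1/k$ is finite, then $K\otimes_kk_1$ is projective.
\end{lem}

\begin{proof}
Let $X$ be a projective Poisson model of $K$ and $X_1$ its normalization in $K\otimes_kk_1$. Let $v$ be the valuation of a prime divisor of $X$. If $v$ is trivial on $k$, then $\OO_v\otimes_kk_1$ is \'etale over $\OO_v$, so $\pi$ is regular above $v$. Otherwise, by Lemma \ref{log}(1), the derivation $\{\cdot,g\}$ is logarithmic for every $g\in\OO_v$. Then $\pi$ is a combination of the bivectors $t\partial_t\wedge\partial_{y_i}$ and $\partial_{y_i}\wedge\partial_{y_j}$ with regular coefficients, and it is regular above $v$ by Lemma \ref{log}(2). So $X_1$ is a Poisson variety.
\end{proof}

\subsection{Divisors}

Let $X$ be a normal projective variety and $L\supset\C$ a subfield of $\C(X)$. A smooth projective model $W$ of $L$ is \emph{adapted} to $X$ if every prime divisor $D$ of $X$ dominates either $W$ or a prime divisor $B$ of $W$. In the second case $\OO_{X,D}\cap L=\OO_{W,B}$.

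\begin{lem}\label{adapted}
Adapted models exist.
\end{lem}

\begin{proof}
Start with any smooth projective model $W_0$. Only finitely many prime divisors of $X$ have an image of codimension at least two in $W_0$, since they lie outside the open set on which $X\dashrightarrow W_0$ is a flat morphism. By Abhyankar's inequality, their valuations restrict to divisorial valuations of $L$. Take a smooth projective model over $W_0$ on which all of these are divisors.
\end{proof}

The next lemma is known (compare \cite[Corollary 13]{KL}). We recall its proof.

\begin{lem}\label{psef}
Let $p:Y\to X$ be a birational morphism from a projective manifold to a normal projective variety. If $D$ is a pseudo-effective divisor on $Y$ and $p_*D\leq0$, then $D\geq0$.
\end{lem}

\begin{proof}
There is an ample divisor $A$ with $H^0(Y,mD+A)\neq0$ for all $m\geq1$ \cite[V.1.4]{Na}. Choose a nonzero rational function $g_m$ in each of these spaces. All the $g_m$ lie in the finite-dimensional space $H^0(X,p_*A)$. So for each prime divisor $E$ of $Y$ the numbers $\ord_Eg_m$ are bounded. Since $\ord_Eg_m+m\ord_ED+\ord_EA\geq0$ for all $m$, we get $\ord_ED\geq0$.
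\end{proof}

\subsection{Regularization of vector fields}

Fix a very ample divisor $A$ on a projective manifold $W$ of dimension $m$. The degree of a birational self-map $g$ of $W$ is $g^*A\cdot A^{m-1}$. We use Weil's theorem in the following form.

\begin{theo}[\cite{We}; see {\cite[\S2]{Ca}}]\label{weil}
Let $\Gamma$ be a group of birational self-maps of $W$ of bounded degree. Then there is a smooth projective model $W'$ of $\C(W)$ such that a subgroup of finite index of $\Gamma$ is contained in $\Aut^0(W')$.
\end{theo}

The following criterion is the main tool of the paper. When $W$ is a surface, it is related to McQuillan's description of foliations of numerical Kodaira dimension zero \cite{McQ}.

\begin{prop}\label{regularize}
Let $X$ be a normal projective variety of dimension $n\geq2$. Let $L\supset\C$ be a subfield which is algebraically closed in $\C(X)$, and let $V\neq0$ be a derivation of $L$. Assume that $V$ preserves $\OO_{X,D}\cap L$ for every prime divisor $D$ of $X$. Then $V$ is regularizable.
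\end{prop}

\begin{proof}
Let $q:X\dashrightarrow W$ be the map to an adapted model, and let $N\subset W$ be the polar divisor of $V$. By hypothesis, no prime divisor of $X$ is mapped into $N$. Let $X^\circ$ be the set of smooth points of $X$ at which $q$ is defined and takes a value outside $N$. Its complement has codimension at least two.

Choose a finite morphism $\rho:X\to\PP^n$ and a general line $\Lambda\subset\PP^n$. Then $C=\rho^{-1}(\Lambda)$ is a smooth irreducible curve contained in $X^\circ$. Choose a connected Euclidean neighbourhood $\Omega_0$ of $\Lambda$ such that $\Omega=\rho^{-1}(\Omega_0)$ is relatively compact in $X^\circ$. The flow $\phi_t$ of $V$ is defined near $q(\overline\Omega)$ for $|t|<\varepsilon$. We obtain holomorphic maps
$$\psi_t=\phi_t\circ q:\Omega\longrightarrow W,$$
which are submersive on a dense open set.

\smallskip\noindent\emph{The flow is birational.}
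Every meromorphic function on $\Omega_0$ is rational \cite{Ba}. The same is then true on $\Omega$. Indeed, let $(e_i)$ and $(e_i^*)$ be bases of $\C(X)$ over $\C(\PP^n)$ which are dual for the trace form. A meromorphic function $g$ on $\Omega$ equals $\sum\Tr(ge_i)e_i^*$, and the traces are meromorphic on $\Omega_0$.

So $h\circ\psi_t\in\C(X)$ for every $h\in L$. The differential of this function vanishes along the fibres of $q$. It is therefore algebraic over $L$, and hence belongs to $L$. This defines dominant rational maps $g_t:W\dashrightarrow W$ with $\psi_t=g_t\circ q$. On a fixed nonempty open subset of $W$ they coincide with $\phi_t$. After shrinking $\varepsilon$ we have $g_sg_t=g_{s+t}$ for $|s|,|t|<\varepsilon$. In particular the $g_t$ are birational and commute. Let $\Gamma$ be the group which they generate.

\smallskip\noindent\emph{The group $\Gamma$ has bounded degree.}
For a nonconstant $h\in L$, let $(h)_\infty$ be its polar divisor on $W$, and let $\delta(h)$ be the intersection number of $C$ with its polar divisor on $X$. Since $W$ is adapted, the pull-backs to $X^\circ$ of the zero divisor and of the polar divisor of $h$ have no common component. Hence
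$$\delta(h)=\deg\,(q|_C)^*\OO_W((h)_\infty).$$
On $\Omega$, the polar divisor of $g_t^*h=h\circ\psi_t$ is at most $\psi_t^*(h)_\infty$. An effective divisor on $\Omega$ has nonnegative degree on $C$, as one sees by moving $\Lambda$. Therefore
$$\delta(g_t^*h)\leq\deg\,(\psi_t|_C)^*\OO_W((h)_\infty)=\delta(h),$$
where the equality holds because $\psi_t|_C$ is homotopic to $q|_C$. The number $\varepsilon$ does not depend on $h$. We may thus iterate, and $\delta(g^*h)\leq\delta(h)$ for all $g\in\Gamma$.

A general curve section $B$ of $W$ by members of $|A|$ is dominated by a curve $\tilde B\subset X$ whose degree is bounded independently of $B$. Applying B\'ezout's theorem to $\tilde B$ and a general level set of $h$, we get
$$(h)_\infty\cdot A^{m-1}=\deg(h|_B)\leq\deg(h|_{\tilde B})\leq c\,\delta(h),$$
with $c$ independent of $h$. Let $h_1,\dots,h_r$ be affine coordinates for the embedding given by $A$. The degree of any $g\in\Gamma$ is then at most $\sum_i(g^*h_i)_\infty\cdot A^{m-1}\leq c\sum_i\delta(h_i)$.

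\smallskip\noindent\emph{Conclusion.}
Apply Theorem \ref{weil}, and let $e$ be the index of the subgroup. Then $g_t=(g_{t/e})^e$ belongs to $G=\Aut^0(W')$. Choose a nonempty open set $O\subset W'$ on which $V$ is regular and on which $g_t$ is its flow for small $t$. For any $w_1,\dots,w_s\in O$, the holomorphic curve $t\mapsto(g_tw_1,\dots,g_tw_s)$ lies in an orbit of $G$. So there is $\eta\in\operatorname{Lie}G$ with $\eta(w_i)=V(w_i)$ for all $i$. Choose the points $w_i$ so that an element of $\operatorname{Lie}G$ is determined by its values at them. Adding one further point of $O$ shows that $V=\eta$ on $O$. Hence $V$ is regular on $W'$.
\end{proof}

\begin{lem}\label{orbits}
Let $V\neq0$ be a regularizable derivation of $M$, and assume that $M$ has transcendence degree one over $k_0=\ker V$. Then there are a finite extension $k_1/k_0$, a connected one-dimensional algebraic group $G$ over $\C$, and an isomorphism $M\otimes_{k_0}k_1\simeq k_1(G)$ which takes $V$ to an invariant vector field defined over $\C$.
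\end{lem}

\begin{proof}
Let $W$ be a smooth projective model on which $V$ is regular, and let $G\subset\Aut^0(W)$ be the Zariski closure of the flow. It is connected and commutative, and its field of invariants is $k_0$. By Rosenlicht's theorem on rational quotients, its general orbits are curves.

If $G$ is affine, it is the product of a torus and at most one copy of $\mathbb G_a$. Suppose that $G$ is not affine. The stabilizers of a faithful action are affine \cite[Chapter 2]{BSU}, so the general orbit is an elliptic curve. The largest connected affine subgroup of $G$ then acts trivially, and $G$ is an abelian variety.

In both cases $G$ has only countably many closed subgroups, and each nontrivial one fixes a proper closed subset of $W$. So the generic stabilizer is trivial. Thus $\dim G=1$, and $M$ is the function field of a $G$-torsor over $k_0$. This torsor becomes trivial over a finite extension.
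\end{proof}

\subsection{Rational Poisson surfaces}

We recall the part of the classification of surfaces that we need.

\begin{lem}\label{surface}
Over an algebraically closed field of characteristic zero, a normal projective rational surface with a nonzero Poisson structure is birational to the plane with a bracket $\{x,y\}=\Phi(x,y)$, where $\Phi$ is a polynomial of degree at most three and of degree at most two in $x$.
\end{lem}

\begin{proof}
On the minimal resolution, the canonical divisor $-\dv\pi$ is relatively nef. By the negativity lemma, $\dv\pi\geq0$ there. Contracting a $(-1)$-curve and blowing up a zero of $\pi$ both preserve the regularity of $\pi$. We may therefore assume that the surface is $\PP^2$ or a Hirzebruch surface $\mathbb F_e$.

An anticanonical divisor of $\mathbb F_e$ is not supported on a minimal section. An elementary transformation at a zero of $\pi$ outside this section replaces $\mathbb F_e$ by $\mathbb F_{|e-1|}$. In this way we reach $\mathbb F_1$, and then $\PP^2$. There $\pi$ is given by a cubic. We choose coordinates in which the cubic passes through the point at infinity of the $x$-axis.
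\end{proof}

\section{Uniruled Poisson structures and Poisson threefolds}

Let $X$ be a normal projective Poisson variety of rank two, with function field $K$. We first study its rulings, using the notation of (\ref{bracket}).

\begin{prop}\label{inequality}
Let $L$ be a ruling of $K$, and let $L'/L$ be a finite extension such that $K'=K\otimes_LL'$ is of the form $L'(x)$. Put $u=\xi(x)/x$. Let $v$ be the valuation of a prime divisor of $X$, nontrivial on $L$, and let $v'$ be an extension of $v$ to $K'$. Then
$$v'\big(uV(h)\big)\geq0\qquad\text{for all } h\in\OO_v\cap L.$$
\end{prop}

\begin{proof}
The derivation $\theta=\{\cdot,h\}=V(h)\xi$ preserves $\OO_v$ and vanishes on $L$. By Lemma \ref{log} it is logarithmic at $v$, and hence at $v'$. It remains to note that $\theta(x)/x=uV(h)$.
\end{proof}

\begin{prop}\label{regularruling}
If $\G$ is not uniruled, then the ruling is regular.
\end{prop}

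\begin{proof}
The divisor of $\xi$ has degree two. If its support is a single geometric point, there is nothing to prove. Otherwise choose two distinct geometric points $p_0,p_\infty$ of its support, and a Galois extension $L'/L$ of degree $d$ over which they are rational. Write $K'=L'(x)$ with $\dv x=p_0-p_\infty$. Let $u=\xi(x)/x$, and let $U\in K^*$ be the norm of $u$. On the conic $P_{L'}$ we have
\begin{equation}\label{divU}
\dv u=\dv\xi-p_0-p_\infty,\qquad
\dv U=d\,\dv\xi-\sum_{\gamma\in\operatorname{Gal}(L'/L)}\gamma(p_0+p_\infty).
\end{equation}

Let $W$ be a model of $L$ adapted to $X$. Let $Y$ be a smooth projective model of $K$ with morphisms $p:Y\to X$ and $q:Y\to W$. Denote by $\dv V$ the divisor of zeros and poles of $V$ on $W$, so that $K_\G\sim-\dv V$. Put
$$\Delta=\dv_Y U+d\,q^*\dv V.$$
By Theorem \ref{CP}, the divisor $-\Delta\sim d\,q^*K_\G$ is pseudo-effective.

We claim that $p_*\Delta\geq0$. Let $D$ be a prime divisor of $X$, with valuation $v$. Suppose first that $D$ dominates a prime divisor $B$ of $W$. There is $h\in\OO_{W,B}$ such that $\ord_BV(h)$ is the coefficient of $B$ in $\dv V$. The coefficient of $D$ in $\Delta$ is then $v(UV(h)^d)$. Now $UV(h)^d$ is the norm of $uV(h)$, so this coefficient is nonnegative by Proposition \ref{inequality}.

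Suppose next that $D$ dominates $W$. It then defines a closed point of $P$. For $h\in L$ with $V(h)\neq0$, the derivation $V(h)\xi$ preserves $\OO_v$, and $V(h)$ is a unit of $\OO_v$. So $\xi$ is regular at this point. If $p_0$ or $p_\infty$ lies above it, then $\xi$ vanishes there, because these points were chosen in the support of $\dv\xi$. By (\ref{divU}), $u$ is regular at every point above $D$. Hence $v(U)\geq0$, and the claim is proved.

Lemma \ref{psef} now gives $\Delta\leq0$ on $Y$. Restricting to the generic fibre $P$ of $q$, we see that $U$ has no zero on $P$. Thus $\dv U=0$ on $P$, and (\ref{divU}) shows that $\dv\xi$ is effective.
\end{proof}

\begin{prop}\label{normalform}
Let $L$ be a regular ruling of $K$. Then $K$ is isomorphic over $L$ to a field $\mathcal A(L,V)$, $\mathcal M(L,V)$ or $\mathcal T(L',\iota,V,f)$. In the last two cases $V$ is regularizable.
\end{prop}

\begin{proof}
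If $\xi$ has a double zero, this point is rational over $L$. Then $K=L(x)$ and $\xi$ is an $L$-multiple of $\partial_x$. After rescaling $V$, we get $K=\mathcal A(L,V)$.

If $\xi$ has two rational zeros, we get in the same way $\xi=x\partial_x$ and $K=\mathcal M(L,V)$. Proposition \ref{inequality}, with $u=1$, shows that $V$ preserves $\OO_{X,D}\cap L$ for every prime divisor $D$ of $X$. So $V$ is regularizable by Proposition \ref{regularize}.

Suppose finally that the two zeros are conjugate over a quadratic extension $L'$, with involution $\iota$. Then $K'=L'(x)$ and $\xi=u\,x\partial_x$ with $u\in L'^*$. Thus $K'=\mathcal M(L',V')$, where $V'=uV$. The involution exchanges the zero and the pole of $x$, so $f=x\,\iota(x)$ belongs to $L^*$. It preserves the bracket and $V'(h)=\{x,h\}/x$, so $\iota V'\iota=-V'$. Hence $K=\mathcal T(L',\iota,V',f)$.

To regularize $V'$, we apply Proposition \ref{regularize} to the normalization $X'$ of $X$ in $K'$. Let $v'$ be the valuation of a prime divisor of $X'$. We may assume that it is nontrivial on $L'$. Consider the discrete valuation rings $R=\OO_{v'}\cap L$ and $R'=\OO_{v'}\cap L'$. Write $L'=L(s)$, where $a=s^2$ is a unit or a uniformizer of $R$. Then $R'$ is a localization of $R[s]$. By Proposition \ref{inequality} we have $V'(R)\subset R'$. The elements of $V'(R)$ are anti-invariant under $\iota$, so
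$$V'(R)\subset R'\cap sL=sR,\qquad V'(s)=\frac{V'(a)}{2s}\in R.$$
Therefore $V'$ preserves $R'$, as required.
\end{proof}

\begin{rem}
By Propositions \ref{models} and \ref{normalform}, the field $\mathcal M(L,V)$ is projective if and only if $V$ is regularizable. The bracket $\{x,y\}=txy$ of the introduction corresponds to $V=ty\partial_y$ on $\C(t,y)$. Its flow $(t,y)\mapsto(t,e^{st}y)$ is not birational, so this Poisson field is not projective.
\end{rem}

\begin{theo}\label{A}
Let $X$ be a normal projective Poisson variety of rank two. Assume that $\F$ is uniruled and that $K=\C(X)$ does not have rational leaves. Then $K$ belongs to exactly one of the following classes, in each of which the foliation $\G$ of $L$ is not uniruled:
\begin{enumerate}
\item $\mathcal A(L,V)$;
\item $\mathcal M(L,V)$, with $V$ regularizable;
\item $\mathcal T(L',\iota,V,f)$, with $V$ regularizable.
\end{enumerate}
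Conversely, all these fields are projective. A complete invariant of $K$ is given by the isomorphism class of, respectively,
$$(L,\G),\qquad (L,\pm V),\qquad \big(L',\ \iota,\ V,\ f\bmod N_{L'/L}(L'^*)\big).$$
\end{theo}

\begin{proof}
The normal forms follow from Propositions \ref{dichotomy}, \ref{regularruling} and \ref{normalform}, and the converse is Proposition \ref{models}. By Proposition \ref{dichotomy}, the Poisson field $K$ determines $L$. It therefore determines $\G$ and $\dv\xi$, and hence the class.

In the first class, replacing $x$ by $gx$ with $g\in L^*$ replaces $V$ by $gV$. So only $\G$ matters.

In the second class, $\dv\xi$ determines $x$ up to the substitutions $x\mapsto gx^{\pm1}$ with $g\in L^*$. They replace $V$ by $\pm V$.

In the third class, $L'$ is the residue field of the zero of $\xi$, and $x$ is determined up to $x\mapsto gx^{\pm1}$ with $g\in L'^*$. These substitutions replace $(V,f)$ by $(\pm V,N_{L'/L}(g)f^{\pm1})$. Finally $f^2$ is a norm, and $\iota$ takes $V$ to $-V$.
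\end{proof}

\begin{theo}\label{B}
Let $X$ be a normal projective Poisson variety of rank two with rational leaves. Then there are a finite extension $k_1$ of its field of Casimirs and a nonzero polynomial $\Phi\in\C[x,y]$ of degree at most three such that
$$K\otimes_kk_1=k_1(x,y),\qquad \{x,y\}=\Phi(x,y).$$
\end{theo}

\begin{proof}
Let $S$ be the closure of the image of $\operatorname{Spec}K\to X\times\operatorname{Spec}k$. It is a projective surface over $k$ with function field $K$. It is covered by the spectra of the subalgebras $k\cdot\OO_X(X_i)$ of $K$, for affine open sets $X_i\subset X$. These subalgebras are closed under the bracket because $k$ is central. The normalization of a Poisson algebra is Poisson \cite{Ka}, so Lemma \ref{surface} applies to the normalization of $S$ over $\bar k$.

By Lemma \ref{basechange}, we may replace $k$ by a finite extension at any stage. We may thus assume that $K=k(x,y)$, where $\{x,y\}\in k[x,y]$ has degree at most two in $x$. Then $L=k(y)$ is a regular ruling. We may also assume that the zeros of $\xi$ are rational over $L$ if they are rational over $\bar k(y)$. We apply Proposition \ref{normalform}.

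In the additive case, dividing the coordinate $x$ of the normal form by $V(y)$ gives $\{x,y\}=1$.

In the multiplicative case, Lemma \ref{orbits} reduces us to $L=k(G)$, where $G$ is $\mathbb G_a$ or $\mathbb G_m$ and $V$ is invariant and defined over $\C$. For $\mathbb G_m$ we obtain $\{x,y\}=\lambda xy$ with $\lambda\in\C^*$. For $\mathbb G_a$ we obtain $\{x,y\}=x$.

In the twisted case, $k$ is algebraically closed in $L'$ by our last reduction, so $\ker V=k$. Lemma \ref{orbits} reduces us to $L'=k(G)$, again with $V$ invariant and defined over $\C$. The composite of $\iota$ with the inversion of $G$ preserves $V$, so it is a translation. After extending $k$ and changing the origin, $\iota$ is the inversion. By Tsen's theorem, $f$ is a norm for $\bar k(G)/\bar k(y)$. After a further extension of $k$, a substitution $x\mapsto gx$ gives $f=1$. Then $K$ is the function field of $S_0\times\operatorname{Spec}k$, where
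$$S_0=(\overline G\times\PP^1)\big/\big((g,x)\sim(g^{-1},x^{-1})\big)$$
carries the bivector $x\partial_x\wedge V$, and $\overline G$ is the smooth compactification of $G$. This is a normal projective Poisson surface over $\C$. It is fibred in rational curves over $\overline G/\iota\simeq\PP^1$, so it is rational. Lemma \ref{surface}, now applied over $\C$, provides $\Phi$.
\end{proof}

\begin{rem}
The extension $k_1/k$ cannot be avoided. The Jacobian bracket on $\C^3$ with Casimir $t=x^3+y^3+z^3$ is quadratic, so it extends to $\PP^3$. Its generic leaf is a diagonal cubic surface, which is not rational over $\C(t)$ by Segre's theorem \cite{Ma}.
\end{rem}

We now turn to dimension three, where every nonzero Poisson structure has rank two.

\begin{theo}\label{Cthm}
Let $X$ be a smooth projective threefold with a nonzero Poisson structure. Then one of the following holds.
\begin{enumerate}
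\item $X$ is birational to the cotangent bundle of a foliation by curves on a projective surface.
\item $X$ is birational to $(W\times\PP^1,\,x\partial_x\wedge V)$, where $V$ is a regular vector field on a smooth projective surface $W$, or to its quotient by a birational involution $(w,x)\mapsto(\iota w,f/x)$ with $\iota_*V=-V$.
\item After a finite extension of its field of Casimirs, $X$ is birational to the product of a Poisson plane $\PP^2$ and a curve.
\item A finite \'etale cover of $X$ is the product of a symplectic K3 or abelian surface and a curve.
\item A finite \'etale cover of $X$ is an equivariant compactification of a commutative algebraic group, and the bivector is invariant.
\end{enumerate}
In cases (2) to (5), $X$ is the image of a dominant rational Poisson map from the product of a projective Poisson surface and a curve, or from a three-dimensional commutative algebraic group with an invariant bivector.
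\end{theo}

\begin{proof}
If $\F$ is uniruled, Theorems \ref{A} and \ref{B} give (1), (2) or (3).

Suppose that $\F$ is not uniruled. By Theorem \ref{CP}, $\pi$ has no divisorial zeros. So $K_\F$ is trivial, and Theorem \ref{LPT} provides an \'etale cover $X'=Y\times Z$. If $\dim Y=2$, then $\pi$ is a global section of the trivial line bundle $\wedge^2T_Y$ on $Y\times Z$, and we are in case (4).

Otherwise the tangent sheaf of $\F$ on $X'$ is trivial, so $\pi=v_1\wedge v_2$ for two global vector fields. Let $G\subset\Aut^0(X')$ be the Zariski closure of the group which they generate. If the general leaf is not algebraic, then $G$ is commutative by Theorem \ref{LPT}, and it has an open orbit. It acts freely on this orbit, and we are in case (5).

If the general leaf is algebraic, the orbits of $G$ are tangent to $\F$. Since $\F$ is not uniruled, $G$ contains neither $\mathbb G_a$ nor $\mathbb G_m$. So $G$ is an abelian variety acting with finite stabilizers, and $\dim G=2$. By the Nishi--Matsumura theorem \cite[Chapter 2]{BSU}, there is a finite \'etale $G$-equivariant map $G\times C\to X'$ for some curve $C$. This is case (4).

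The last assertion needs a proof only in case (2). Let $H\subset\Aut^0(W)$ be the Zariski closure of the flow of $V$. If $H$ has an open orbit, then $W\times\PP^1$ is birational to the commutative group $H\times\mathbb G_m$, and the bivector is invariant. Otherwise Lemma \ref{orbits} applies. Then $W\times\PP^1$ is dominated by $(\overline G\times\PP^1)\times C$, where $G$ is a one-dimensional group and $C$ is a curve.
\end{proof}

\end{document}
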